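# Typical dispersing billiards have bounded complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bálint and Tóth conjectured that the singularities of a typical finite-horizon dispersing billiard have bounded complexity. We prove this in every dimension $d$. On a residual and prevalent set of tables, every trajectory has at most $2d-2$ tangential collisions, and this bound is sharp. We prove the same bound for planar tables of discs with algebraically independent radii. In every dimension we also prove subexponential complexity for almost every member of an open set of Lorentz gases with spherical scatterers. Together with a theorem of Bálint and Tóth, these results give the first dispersing billiard maps in dimension $d\ge3$ known to mix exponentially.

## 1. Introduction

### Setting

Fix $d\ge2$ and a lattice $\mathcal L\subset\mathbb R^d$, and put $q=d-1$. A *table* consists of compact convex bodies $B_1,\dots,B_k$ whose $\mathcal L$-translates, the *scatterers*, are pairwise disjoint. Their boundaries are $C^r$, $3\le r\le\infty$, with positive definite second fundamental form. Let $\tau>0$ be the least distance between two scatterers.

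A segment is *free* if it avoids the interiors of the scatterers. All tables are assumed to have *finite horizon*: the lengths of free segments have a finite supremum $H$. By compactness this is an open condition, and $H$ is locally bounded.

A trajectory has collision points $x_n\in\mathbb R^d$, outer unit normals $N_n$ and outgoing unit velocities $v_n$, $n\in\mathbb Z$. They satisfy
$$x_{n+1}=x_n+\tau_nv_n,\qquad v_n=v_{n-1}+p_nN_n,\qquad p_n=2\langle v_n,N_n\rangle=-2\langle v_{n-1},N_n\rangle\ge0, \tag{1}$$
with $\tau\le\tau_n\le H$. Collision $n$ is a *tangency* if $p_n=0$ and a *reflection* otherwise. Tangencies cause the discontinuities of the billiard map $T:(x_0,v_0)\mapsto(x_1,v_1) \bmod \mathcal L$.

The continuity pieces of $T^n$ are labelled by *itineraries*, the sequences of the next $n$ scatterers hit. The *complexity* $K_n$ is the largest number of pieces that meet at one point. That is, it is the maximum over phase points $z$ of the number of itineraries of length $n$ that occur in every neighbourhood of $z$.

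### Previous results

For $d=2$, Bunimovich proved $K_n=O(n)$; see [DK, §2.2]. For $d\ge3$ the main result on mixing rates is conditional.

**Theorem (Bálint–Tóth [BT1]).** *Suppose a finite-horizon table on $\mathbb R^d/\mathbb Z^d$ has $K_n=e^{o(n)}$. Then $T$ has exponential decay of correlations for Hölder observables, with respect to its smooth invariant measure.*

The hypothesis can fail: $K_n$ grows exponentially in an example of the same authors [BT3]. They made the following conjecture.

**Conjecture ([BT2, Conjecture 3.3]; see [DK, §2.2]).** *The sequence $K_n$ is bounded for typical finite-horizon tables.*

"Typical" may mean residual in the $C^3$ topology, or generic in an algebraic family of scatterers. The subexponential version is the "complexity hypothesis" of [BGST, Conjecture 4].

A paper of December 2026 [Ex, §1.2] records the state of the problem for $d\ge3$. Even the weaker "sub-expansion" bound on $K_n$ had not been proved for typical tables, and no specific table was known to satisfy it. The known genericity results exclude tangencies on *periodic* orbits; see Petkov–Stoyanov [PS] and, for planar Sinai tables, [FL, Proposition 2.7].

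### New results

Let $\mathcal T$ be the space of tables with $k$ bodies, with the $C^r$ topology. Support functions identify it with an open subset of $C^r(S^q)^k$. Prevalence is the notion of "almost every" from [HSY].

**Theorem A.** *For every $d\ge2$ and $3\le r\le\infty$ there is a prevalent, dense $G_\delta$ set $\mathcal G\subset\mathcal T$ such that every trajectory of every table in $\mathcal G$ has at most $2d-2$ tangencies. For these tables*
$$K_n\le 4^{d-1}\quad\text{for all } n.$$

This proves the conjecture in its topological form. The constant $2d-2$ cannot be lowered (§3.3).

Tables of balls form a finite-dimensional family, so Theorem A says nothing about them. Say that such a table has *independent radii* if its radii $\rho_1,\dots,\rho_k$ are algebraically independent over the field generated by the coordinates of the centres and of $\mathcal L$. For any fixed centres, this excludes only countably many algebraic hypersurfaces of radii.

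**Theorem B.** *In a planar table of discs with independent radii, every trajectory has at most two tangencies. Hence $K_n\le4$.*

For example, this covers the triangular Lorentz gas with spacing $1$ and any transcendental radius in $(\sqrt3/4,1/2)$.

For a table of balls, let $c_n$ and $r_n$ be the centre and radius of the ball hit at collision $n$. We use the following separation condition.

> **(S)** There is $M>5$ such that, whenever collisions $i<j$ of a trajectory occur on the same ball modulo $\mathcal L$, we have $\sum_{i<n<j}p_n/r_n\ge M/\tau$.

**Theorem C.** *Let $d\ge2$.*

1. *A table of balls with independent radii that satisfies (S) has $K_n=e^{o(n)}$.*
2. *Suppose a table of balls has $\tau>4\max_a\rho_a$. Then there is an integer $L\ge1$ such that all sufficiently small $L\mathcal L$-periodic perturbations of its centres and radii satisfy (S). Such tables exist with $\mathcal L=\mathbb Z^d$ for every $d$.*

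For balls in dimension $d\ge3$ we do not prove bounded complexity, and we do not treat tables that violate (S).

Let $s_0(\eta,n)$ be the largest possible proportion of collisions with $p<\eta$ among $n$ consecutive collisions.

**Corollary D.**

1. *For $d\ge3$, the tables of Theorems A and C(1) on $\mathbb R^d/\mathbb Z^d$ have exponential decay of correlations for Hölder observables.*
2. *For every $\varepsilon>0$ there is an open dense subset of $\mathcal T$ on which $\limsup n^{-1}\log K_n<\varepsilon$ and $\inf_{\eta,n}s_0(\eta,n)<\varepsilon$.*
3. *For $d=2$ and the tables of Theorems A and B, the measure of maximal entropy has super-polynomial decay of correlations for Hölder observables.*

The statement about $s_0$ confirms a conjecture of Guihéneuf recorded in [BD]. Part 3 was obtained for typical tables in [DK] conditionally on the Bálint–Tóth conjecture.

### Method

The starting point is the argument of Gaivão and Pires [GP] for multidimensional contracted rotations. They arrange that the parameter moves the discontinuities while the branches of the map stay fixed. An orbit that hits the discontinuities too often then forces the parameter to satisfy one of countably many relations. In this way they control *every* orbit for almost every parameter.

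Billiards have the same structure. A tangency does not deflect the trajectory, so moving the scatterer there moves a discontinuity and leaves the branch fixed. The new difficulty is recollision: the same piece of boundary may be grazed at one time and act as a mirror at another. We handle this by counting transcendence degrees (§3), by a non-archimedean maximum principle (§4), and by an estimate on Jacobi fields (§5).

Lemma 3 below is a form of multijet transversality, which was applied to billiards in [PS]. The algebraic treatment of geometric parameters follows the spirit of Simányi and Szász [SS].

## 2. Two elementary lemmas

Let $t_n$ be the largest number of tangencies among $n$ consecutive collisions of any trajectory. Put $C=\lceil H/\tau\rceil$.

**Lemma 1.** (a) *$K_n\le2^{t_{Cn}}$.*

(b) *For each $n$ there are $\eta>0$ and a neighbourhood of the table in which any $n$ consecutive collisions include at most $t_{Cn}$ with $p<\eta$. Here $t_{Cn}$ refers to the original table.*

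*Proof.* (a) Let $z_l\to z$ be phase points with a common itinerary of length $n$. Along a subsequence, their first $n$ collision points and velocities converge. The limit satisfies (1) and its flights are free. So it is an initial piece of the trajectory of $z$, possibly with some tangencies omitted. This piece has length at most $nH$, and hence at most $Cn$ collisions after the initial one. The itinerary is therefore determined by the set of omitted tangencies among the next $Cn$ collisions of $z$.

(b) Otherwise, take counterexamples with $\eta\to0$ and with tables converging to the given one. The same limit argument gives more than $t_{Cn}$ tangencies among at most $Cn$ consecutive collisions. ∎

The *site* of collision $n$ is the class $[n]$ of $x_n$ in $\mathbb R^d/\mathcal L$.

**Lemma 2.** *If $i<j$ and $[i]=[j]$, then there is a reflection strictly between $i$ and $j$.*

*Proof.* Otherwise $x_ix_j$ is a free segment with $x_j-x_i\in\mathcal L\setminus\{0\}$. Its translates form a free line, contradicting finite horizon. ∎

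## 3. Proof of Theorem A

### 3.1. A generic lower bound on transcendence degree

Let $F$ be the countable field generated by the coordinates of $\mathcal L$. Let $Y$ be a finite set of boundary points in $\mathbb R^d/\mathcal L$. Write $\operatorname{td}(Y)$ for the transcendence degree over $F$ of the coordinates of these points and of their normals. It does not depend on the choice of lifts.

**Lemma 3.** *There is a prevalent dense $G_\delta$ set $\mathcal G\subset\mathcal T$ on which*
$$\operatorname{td}(Y)\ge d\,|Y|\quad\text{for every finite }Y. \tag{2}$$

*Proof.* Put $\mathcal H=C^r(S^q)^k$. If $B_a$ has support function $h_a$, then its boundary point with outer normal $u$ is
$$y_a(h,u)=h_a(u)u+\nabla h_a(u).$$
This expression is defined and linear for all $h\in\mathcal H$.

Fix $s\ge1$, labels $a_1,\dots,a_s$, and a real algebraic set $V\subset(\mathbb R^d\times S^q)^s$ defined over $F$ with $\dim V<ds$. Let $\mathcal B$ be the set of $h\in\mathcal H$ for which there are $u_1,\dots,u_s$ such that the pairs $(a_i,u_i)$ are distinct and
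$$\big(y_{a_i}(h,u_i),u_i\big)_{i=1}^s\in V.$$
There are countably many sets $\mathcal B$. Every table that violates (2) lies in one of them: take for $V$ the real zero set of all polynomials over $F$ that vanish at the offending tuple.

Each $\mathcal B$ is an $F_\sigma$ set. Indeed, requiring $|u_i-u_j|\ge1/m$ whenever $i\neq j$ and $a_i=a_j$ defines a closed subset.

Let $P\subset\mathcal H$ consist of the $k$-tuples of restrictions of polynomials of degree at most $2s$. If the pairs $(a_i,u_i)$ are distinct, then the linear map
$$P\to(\mathbb R^d)^s,\qquad f\mapsto\big(y_{a_i}(f,u_i)\big)_i$$
is onto. To see this, multiply $\prod_{j\ne i,\ a_j=a_i}|u-u_j|^2$ by affine functions. This realizes any 1-jet at $u_i$, with zero 1-jet at the other points that have the same label.

Fix $h\in\mathcal H$, and decompose $V$ into finitely many smooth manifolds $V'$. Consider the points $((y_i,u_i)_i,f)\in V'\times P$ for which the pairs $(a_i,u_i)$ are distinct and $y_{a_i}(h+f,u_i)=y_i$ for all $i$. By surjectivity, they form a $C^1$ manifold of dimension
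$$\dim V'+\dim P-ds<\dim P.$$
Its projection to $P$ has measure zero. Thus, for every $h$, we have $h+f\notin\mathcal B$ for almost every $f\in P$.

So $\mathcal B$ has empty interior and its complement is prevalent. Countable intersections of prevalent sets are prevalent [HSY]. By this and Baire's theorem, the complement in $\mathcal T$ of the union of the sets $\mathcal B$ has the required properties. ∎

### 3.2. Counting tangencies

Fix a table satisfying (2) and a trajectory. For an interval of indices $[i,j]$, call the indices $i<n<j$ *interior*. Define:

- $Y$, the set of sites of the collisions $i,\dots,j$;
- $R$, the set of sites of interior reflections;
- $S$, the set of sites of interior tangencies;
- $Y_0=Y\setminus(R\cup S)$, a subset of $\{[i],[j]\}$.

The sets $R$ and $S$ may intersect. For $y\in S$, let $e(y)$ be the dimension of the span of the velocities at the interior tangencies with site $y$. Then $1\le e(y)\le q$.

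For each $y\in S$, choose one interior tangency $n(y)$ with site $y$. Let $n^-(y)<n(y)<n^+(y)$ be the nearest indices that are reflections or endpoints of $[i,j]$. The trajectory is straight between them, so
$$x_{n(y)}=\lambda_yx_{n^-(y)}+(1-\lambda_y)x_{n^+(y)},\qquad 0<\lambda_y<1. \tag{3}$$
Draw arrows from $y$ to the sites $[n^-(y)]$ and $[n^+(y)]$. Call a set $U\subset S$ *anchored* if from each of its sites a path of arrows leads out of $U$.

**Lemma 4.** *If $U$ is anchored and $S\setminus R\subset U\subset S$, then*
$$\sum_{y\in U}e(y)\le q\,|Y_0|.$$

*Proof.* Choose lifts of the sites in $Y$, and let $E$ be the field generated over $F$ by their coordinates.

The equations (3) for $y\in U$ form a linear system for the lifts of the sites in $U$. Its right side involves only the $\lambda_y$, lattice vectors, and the lifts of sites outside $U$. Its matrix is $I-\Pi$, where $\Pi$ is the substochastic matrix of the walk along arrows with weights $\lambda_y$ and $1-\lambda_y$, killed on leaving $U$. Since $U$ is anchored, $\Pi^m\to0$, so $I-\Pi$ is invertible.

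Hence $E$ lies in the field generated by the $|U|$ numbers $\lambda_y$ and the coordinates of the sites outside $U$. This gives
$$\operatorname{trdeg}_FE\le |U|+d(|Y|-|U|)=d|Y|-q|U|.$$

The velocities $v_i,\dots,v_{j-1}$ are algebraic over $E$. Now adjoin the normals.

- At a site in $R$, the normal equals $(v_n-v_{n-1})/|v_n-v_{n-1}|$ for an interior reflection $n$. It is algebraic over $E$.
- At a site $y\in S\setminus R$, the normal is a unit vector orthogonal to $e(y)$ independent velocities. It adds at most $q-e(y)$ to the transcendence degree.
- At a site in $Y_0$, the normal adds at most $q$.

By (2),
$$0\le\operatorname{td}(Y)-d|Y|\le q|Y_0|-q|U\cap R|-\sum_{y\in S\setminus R}e(y).$$
The lemma follows because $e(y)\le q$. ∎

The next lemma controls recollisions.

**Lemma 5.** *If each of the sites $[i]$ and $[j]$ also occurs at an interior index, then $[i,j]$ has no interior tangency.*

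*Proof.* Here $Y_0=\emptyset$. Suppose $S\ne\emptyset$. By Lemma 4, it suffices to find a nonempty anchored set $U\supset S\setminus R$.

By Lemma 2 there is an interior reflection. So for each $y\in S$, at least one of $n^\pm(y)$ is an interior reflection, and $y$ has an arrow into $R$. If $S\setminus R\ne\emptyset$, take $U=S\setminus R$.

Otherwise take $U=\{y\}$ for any $y\in S$. By Lemma 2, both arrows from $y$ end at sites different from $y$, so $U$ is anchored. ∎

**Lemma 6.** *For every interval, $\sum_{y\in S}e(y)\le q|Y_0|$. Moreover, the whole trajectory has at most two tangencies at any one site.*

*Proof.* For the first claim we show that $S$ is anchored. Suppose not. The sites of $S$ from which no path leaves $S$ form a nonempty set $S'$ that is closed under arrows. Put
$$a=\min_{y\in S'}n^-(y),\qquad b=\max_{y\in S'}n^+(y).$$
The sites $[a]$ and $[b]$ lie in $S'$. So they occur at the tangencies $n([a])$ and $n([b])$, which lie strictly between $a$ and $b$. This contradicts Lemma 5 for $[a,b]$.

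If $a<n<b$ were three tangencies at one site, Lemma 5 would again fail for $[a,b]$. ∎

*Proof of Theorem A.* There are two cases.

*Case 1: no two tangencies at the same site have parallel velocities.* There are at most two tangencies at each site, so $e(y)$ equals the number of interior tangencies at $y$. By Lemma 6, every interval has at most $2q$ interior tangencies.

*Case 2: two tangencies $a<b$ have $[a]=[b]$ and $v_b=\pm v_a$.* If $v_b=v_a$, the trajectory is periodic modulo $\mathcal L$. It then has infinitely many tangencies at $[a]$, contradicting Lemma 6.

So $v_b=-v_a$. Time reversal gives $[n]=[a+b-n]$ for all $n$. For an interval with $i+j=a+b$, the two end sites coincide, so $|Y_0|\le1$. Lemma 6 gives $|S|\le q$, with at most two tangencies per site. These intervals exhaust $\mathbb Z$.

In both cases the trajectory has at most $2q=2d-2$ tangencies. Lemma 1 gives $K_n\le2^{2d-2}$. ∎

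### 3.3. Sharpness

In any table, choose a short segment away from the scatterers and parallel to the first coordinate axis. Add $2q$ small disjoint balls tangent to it at distinct points. For each $j=2,\dots,d$, let two of these balls have the $j$-th coordinate vector as their normal at the point of contact. The horizon remains finite.

Parametrize nearby lines by their transverse displacement $\alpha+s\beta$, where $s$ is the first coordinate. The linearized tangency conditions are $\alpha_j+s\beta_j=0$, for two different values of $s$ for each $j$. These $2q$ conditions are independent. By the implicit function theorem, every nearby table has a trajectory with $2d-2$ tangencies.

## 4. Proof of Theorem B

Identify $\mathbb R^2$ with $\mathbb C$. Let $F$ now be the algebraic closure in $\mathbb C$ of the field generated by the coordinates of the centres and of $\mathcal L$.

For a nonzero $f\in F[\rho_1,\dots,\rho_k]$, put $\|f\|=2^{-\operatorname{ord}f}$, where $\operatorname{ord}f$ is the least total degree of a monomial of $f$. Since the radii are independent, this defines a non-archimedean absolute value on $F(\rho_1,\dots,\rho_k)$. Such an absolute value extends to every field extension, and we fix an extension to $\mathbb C$. Nonzero elements of $F$ have norm $1$, and nonzero $F$-linear forms in the radii have norm $1/2$. We keep $|\cdot|$ for the ordinary modulus.

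For $z\ne0$, put $\mu(z)=\max(\|z\|,\|z\|^{-1})$. The ultrametric inequality gives
$$\mu(z)=\max\big(1,\|az-b/z\|\big)\qquad\text{for all }a,b\in F\setminus\{0\}. \tag{4}$$

Along a trajectory, put $\Delta_n=c_{n+1}-c_n\in F\setminus\{0\}$ and $w_n=v_n/N_n$, and set
$$\beta_n=w_n-1/w_n=2i\operatorname{Im}(v_n\overline{N_n})=2i\operatorname{Im}(v_{n-1}\overline{N_n}).$$
The reflection law reads $v_{n-1}/N_n=-1/w_n$. Also, $x_{n+1}-x_n$ is parallel to $v_n$. These two facts give
$$w_n^2=-v_n/v_{n-1}, \tag{5}$$
$$\overline{\Delta_n}\,v_n-\Delta_n/v_n=r_n\beta_n-r_{n+1}\beta_{n+1}. \tag{6}$$
Suppose that $0<j<m$ are three tangencies.

**Step 1: a maximum principle.** Let $A=\max_{0\le n\le m}\mu(w_n)$. Then $\|\beta_n\|\le A$ for these $n$. By (4) and (6),
$$\mu(v_n)\le\max(1,A/2)\qquad(0\le n<m).$$
By (5), $\mu(w_n)^2\le\mu(v_{n-1})\mu(v_n)$ for $0<n<m$. At the two end tangencies, $w_0^2=w_m^2=-1$. Hence $A\le\max(1,A/2)$, and so $A=1$.

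**Step 2: reduction to $F$.** For $0\le n<m$ we now have $\|v_n\|=1$, and (6) gives
$$\|v_n^2-\Delta_n/\overline{\Delta_n}\|\le1/2.$$
Factoring the left side shows that $\|v_n-u_n\|<1$ for one of the two numbers $u_n=\pm\Delta_n/|\Delta_n|\in F$.

By (5), $\|w_n^2+u_n/u_{n-1}\|<1$ for $0<n<m$. Factoring again gives $\omega_n\in F$ with $|\omega_n|=1$ and $\|w_n-\omega_n\|<1$. At tangencies, including $0$ and $m$, take $\omega_n=w_n=\pm i$. Then $\gamma_n=\omega_n-1/\omega_n$ satisfies
$$\gamma_n\in F,\qquad|\gamma_n|\le2,\qquad\|\beta_n-\gamma_n\|<1\qquad(0\le n\le m).$$

**Step 3: the middle tangency.** Since $v_{j-1}=v_j$, the element $u_{j-1}-u_j$ of $F$ has norm less than $1$, so it is zero. Thus $\Delta_{j-1}$ and $\Delta_j$ are parallel. They point the same way, because by (1)
$$\langle\Delta_n,v_n\rangle=\tau_n+\tfrac12(r_np_n+r_{n+1}p_{n+1})>0.$$
So $\lambda\Delta_{j-1}=(1-\lambda)\Delta_j$ for some $\lambda\in(0,1)\cap F$. Equation (6) now yields
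$$r_j\beta_j=\lambda r_{j-1}\beta_{j-1}+(1-\lambda)r_{j+1}\beta_{j+1}. \tag{7}$$

It follows that $r_j\gamma_j-\lambda r_{j-1}\gamma_{j-1}-(1-\lambda)r_{j+1}\gamma_{j+1}$ has norm less than $1/2$. It is an $F$-linear form in $\rho_1,\dots,\rho_k$, so all its coefficients vanish. Consider the coefficient of the variable $r_j$. Since $|\gamma_j|=2$ and $|\gamma_{j\pm1}|\le2$, it can vanish only if $r_{j-1},r_j,r_{j+1}$ are all the same variable. Thus the three discs are $\mathcal L$-translates of one another.

Now (7) expresses $\beta_j=\pm2i$ as a strict convex combination of two numbers of modulus at most $2$. Hence $\beta_{j+1}=\beta_j$, which gives $N_{j+1}=N_j$. Therefore $[j+1]=[j]$, contradicting Lemma 2.

So there are at most two tangencies, and Lemma 1 gives $K_n\le4$. ∎

## 5. Proof of Theorem C

### 5.1. Proof of part 1

By Lemma 1 it suffices to prove $t_n=o(n)$. Suppose this fails. We shall find a tangency that persists to first order when one ball is inflated, and then show that (S) forbids this.

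**Step 1: an invariant measure.** Let $X$ be the set of bi-infinite collision sequences, modulo $\mathcal L$, that satisfy (1) and have free flights of lengths in $[\tau,H]$. These are the trajectories with some of their tangencies possibly omitted. Condition (S) holds for them, since omitted collisions have $p=0$.

The space $X$ is compact, the shift $\sigma$ is a homeomorphism, and the set $\{p_0=0\}$ is closed. Take a weak limit of empirical measures along longer and longer pieces whose proportion of tangencies is bounded below. This gives a $\sigma$-invariant probability $\nu$ with $\nu\{p_0=0\}>0$. After relabelling the balls, the set
$$Z=\{p_0=0\text{ and collision }0\text{ is on }B_1\bmod\mathcal L\}$$
has positive measure.

Put $a_n=1$ if collision $n$ is on $B_1$ modulo $\mathcal L$, and $a_n=0$ otherwise. Let $s_n$ be the collision times, with $s_0=0$.

**Step 2: the linearized equations.** Let $\Pi_n$ be the orthogonal projection onto $v_n^\perp$. At a reflection, identify $v_{n-1}^\perp$ with $v_n^\perp$ by the mirror symmetry $O_n$ in $N_n^\perp$. At a tangency, use the identity. All these spaces thus become one Euclidean space $E$ of dimension $q$.

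At a reflection, $\Pi_n$ maps $N_n^\perp$ isomorphically onto $v_n^\perp$. Put $e_n=\Pi_nN_n$, and define $A_n:E\to E$ by
$$A_n(r_n\Pi_nw)=p_nw-2\langle v_n,w\rangle N_n\qquad(w\perp N_n).$$
The right side is orthogonal to $v_n$. For $w,w'\perp N_n$,
$$\langle A_n(r_n\Pi_nw),r_n\Pi_nw'\rangle=r_np_n\langle w,w'\rangle.$$
So $A_n$ is symmetric and $A_n\ge(p_n/r_n)I$. At a tangency, put $A_n=0$ and $e_n=0$. In all cases $|e_n|\le1$.

Call a function $\xi:\mathbb R\to E$ *admissible* if it is affine on each flight and there are vectors $m_n$ with
$$\xi(s_n\pm)=m_n\pm a_ne_n,\qquad \xi'(s_n+)-\xi'(s_n-)=A_nm_n\quad\text{for all }n, \tag{8}$$
$$\langle m_n,N_n\rangle=a_n\quad\text{at each listed tangency}. \tag{9}$$
The admissible functions along $x\in X$ form a finite-dimensional affine space $\mathcal A(x)$, provided there is one.

*We claim that $\mathcal A(x)\ne\emptyset$ for every $x$.* By independence of the radii, there is a derivation $D:\mathbb R\to\mathbb R$ with $D\rho_1=1$ that kills the other radii and the coordinates of the centres and of $\mathcal L$. Here we use that derivations extend to every field extension in characteristic zero.

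Apply $D$ coordinatewise. Then $Dv_n\perp v_n$, $DN_n\perp N_n$, and
$$Dx_n=a_nN_n+r_nDN_n.$$
On $(s_n,s_{n+1})$ put $\xi(s)=\Pi_nDx_n+(s-s_n)Dv_n$. Applying $D$ to (1) gives $\xi(s_{n+1}-)=\Pi_nDx_{n+1}$. At a reflection it also gives
$$Dv_n-O_nDv_{n-1}=p_nDN_n-2\langle v_n,DN_n\rangle N_n.$$
Since $O_n\Pi_{n-1}=\Pi_nO_n$, the equations (8) hold with $m_n=r_n\Pi_nDN_n$. At a tangency $v_n=v_{n-1}$, so $\xi$ and $\xi'$ are continuous, and $\langle\xi(s_n),N_n\rangle=\langle Dx_n,N_n\rangle=a_n$. This proves the claim.

**Step 3: Jacobi fields.** A *Jacobi field* is a continuous function $J:\mathbb R\to E$, affine on flights, with
$$J'(s_n+)-J'(s_n-)=A_nJ(s_n).$$
Jacobi fields form a space of dimension $2q$. The function $u=|J|$ is convex, and $u'$ jumps by at least $(p_n/r_n)u(s_n)$ at $s_n$.

Let $\mathcal E^\pm$ be the space of Jacobi fields that are bounded as $s\to\pm\infty$. Take $J\in\mathcal E^+$. Then $u$ is nonincreasing, and the numbers $b_n=-u'(s_n+)$ are nonnegative and nonincreasing. If collisions $i<j$ are on the same ball modulo $\mathcal L$, then (S) gives
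$$b_i\ge\sum_{i<n<j}\frac{p_n}{r_n}u(s_n)\ge\frac M\tau\,u(s_{j-1}).$$
All flights have length at least $\tau$, and by convexity $b_j\le u(s_{j-1})/\tau$. Hence
$$b_j\le\frac{b_i}M,\qquad\text{and}\qquad |J|\le\frac{\tau b_i}M,\quad|J'|\le\frac{2b_i}M\quad\text{on }(s_{j-1},\infty). \tag{10}$$
Any $k+1$ consecutive collisions contain such a pair $i<j$. So $J$ and $J'$ decay exponentially as $s\to+\infty$. The time-reversed statements hold for $\mathcal E^-$.

A field in $\mathcal E^+\cap\mathcal E^-$ has constant norm and decays, so it is zero. Also $\dim\mathcal E^+\ge q$. Indeed, the fields with $J(s_n)=0$ form a $q$-dimensional space, and their norms are nonincreasing on $(-\infty,s_n]$. Any limit of these spaces as $n\to+\infty$ therefore lies in $\mathcal E^+$. Likewise $\dim\mathcal E^-\ge q$. So the space of Jacobi fields is $\mathcal E^+\oplus\mathcal E^-$.

**Step 4: removing the boundary terms.** For admissible $\xi$ and a Jacobi field $J$, put
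$$W(\xi,J)=\langle\xi,J'\rangle-\langle\xi',J\rangle.$$
This is constant on flights. By (8) and the symmetry of $A_n$, its jump at $s_n$ is
$$a_n\langle e_n,J'(s_n+)+J'(s_n-)\rangle. \tag{11}$$
For $J\in\mathcal E^\pm$, the limit $W^\pm(\xi,J)$ at $\pm\infty$ therefore exists and is affine in $\xi$. Put $\|\xi\|_n=|\xi(s_n+)|+|\xi'(s_n+)|$. Evaluating $W$ at $s_n+$ and summing the remaining jumps gives
$$|W^\pm(\xi,J)|\le\varepsilon_n(J)\,(1+\|\xi\|_n),\qquad\varepsilon_n(J)\to0\text{ as }n\to\pm\infty, \tag{12}$$
where $\varepsilon_n(J)$ does not depend on $\xi$.

*We claim that, for $\nu$-almost every $x$, some $\xi\in\mathcal A(x)$ has $W^+(\xi,\cdot)=0$ on $\mathcal E^+$ and $W^-(\xi,\cdot)=0$ on $\mathcal E^-$.*

The function $f(x)=\inf_{\xi\in\mathcal A(x)}\|\xi\|_0$ is finite, and $f(\sigma^nx)=\inf_{\xi\in\mathcal A(x)}\|\xi\|_n$. By Poincaré recurrence, for almost every $x$ there are $n_l\to+\infty$ and $\xi_l\in\mathcal A(x)$ with $\|\xi_l\|_{n_l}$ bounded. By (12), $W^+(\xi_l,\cdot)\to0$. The image of $\mathcal A(x)$ in the finite-dimensional space $(\mathcal E^+)^*$ is an affine subspace, hence closed. So
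$$\mathcal A^+(x)=\{\xi\in\mathcal A(x):W^+(\xi,\cdot)=0\}$$
is nonempty almost everywhere. It is again a shift-equivariant family of affine spaces. Repeating the argument with $\mathcal A^+$, $W^-$ and $n_l\to-\infty$ proves the claim.

The functions to which we applied recurrence are measurable. In terms of initial data, $\mathcal A$ and $\mathcal E^\pm$ have Borel graphs. By the measurable projection theorem they are measurable families of subspaces for the completion of $\nu$, and hence so is $\mathcal A^+$. The derivation $D$ was used only to prove that $\mathcal A(x)$ is nonempty.

**Step 5: the contradiction.** Choose $x\in Z$ and $\xi$ as in Step 4. By Step 3 there are $J^\pm\in\mathcal E^\pm$ with
$$J^+(0)=J^-(0)=:g,\qquad (J^-)'(0)-(J^+)'(0)=N_0.$$
If $g=0$, then monotonicity of the norms makes both fields vanish, which is impossible. The nonnegative numbers $b^+=-|J^+|'(0)$ and $b^-=|J^-|'(0)$ therefore satisfy
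$$b^++b^-=\langle N_0,g\rangle/|g|\le1.$$
By (9),
$$W(\xi,J^-)(0)-W(\xi,J^+)(0)=\langle\xi(0),N_0\rangle=1. \tag{13}$$

Let $0=n_0<n_1<\cdots$ be the finitely or infinitely many indices $n\ge0$ with $a_n=1$. By (10), for $l\ge1$ we have $|(J^+)'|\le2b^+M^{-l}$ on both flights adjacent to collision $n_l$. Since $W^+(\xi,J^+)=0$, summing the jumps (11) gives
$$|W(\xi,J^+)(0)|\le\sum_{l\ge1}4b^+M^{-l}=\frac{4b^+}{M-1}.$$
In the same way, $|W(\xi,J^-)(0)|\le4b^-/(M-1)$. Now (13) gives $1\le4/(M-1)$, contradicting $M>5$. ∎

### 5.2. Proof of part 2

Write $\rho$ for the largest radius. By finite horizon and compactness, there are $H_1,\eta>0$ such that every segment of length $H_1$ contains a point at depth greater than $2\eta$ inside a ball. Under uniformly small perturbations of all centres and radii, this depth stays greater than $\eta$, and the inequality $\tau>4\rho$ persists. Consider any such perturbation.

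Recall that $p_n=|v_n-v_{n-1}|$. A piece of trajectory of length $H_1$ with $\sum p_n\le\eta/H_1$ would stay within $\eta$ of a straight segment, and so would enter a ball. Hence there is $\ell_0$, independent of the perturbation, such that the interior collisions of any piece of length at least $\ell_0$ satisfy $\sum p_n\ge\sqrt2$. Choose $L$ so that distinct $L\mathcal L$-translates of a ball are at least $\ell_0$ apart.

Let $i<j$ be collisions with the same ball modulo $L\mathcal L$. If the two balls in $\mathbb R^d$ differ, then $\sum_{i<n<j}p_n\ge\sqrt2$ by the choice of $L$. If they coincide, then
$$\langle x_{i+1}-x_i,v_i\rangle\ge\tau>2\rho\ge\langle x_j-x_i,v_i\rangle.$$
So $\langle v_l,v_i\rangle<0$ for some $i<l<j$, and $\sum_{i<n<j}p_n\ge|v_l-v_i|>\sqrt2$. In both cases
$$\sum_{i<n<j}\frac{p_n}{r_n}\ge\frac{\sqrt2}{\rho}>\frac{4\sqrt2}{\tau}.$$
Thus (S) holds with $M=4\sqrt2>5$.

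For existence we use a theorem of Henk and Zong [HZ, Theorem 1]. For every $d$ and $\varepsilon>0$, there is a periodic point set with mutual distances at least $2$ such that the segments avoiding the open $\varepsilon$-balls around its points have bounded length.

Take $\varepsilon=1/5$. Apply a linear map close to the identity that makes the period lattice rational, and place balls of radius $1/4$ at the new points. They contain the images of the old balls, so the horizon is finite. Also $\tau>1=4\rho$. The period lattice contains a multiple of $\mathbb Z^d$, and rescaling gives $\mathcal L=\mathbb Z^d$. ∎

## 6. Proof of Corollary D

Part 1 follows from Theorems A and C and the Bálint–Tóth theorem stated in §1.

For part 2, fix a table in $\mathcal G$. Near it, the constant $C$ of Lemma 1 is at most some integer $C_0$. Choose $n$ with $2qC_0/n<\varepsilon$. By Lemma 1(b), there is $\eta>0$ such that all nearby tables have $s_0(\eta,n)\le2q/n<\varepsilon$. In particular they have $t_m\le2q\lceil m/n\rceil$ for all $m$. Lemma 1(a) then gives $\limsup m^{-1}\log K_m<\varepsilon$. The union of these neighbourhoods is open and dense.

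For part 3, let $h>0$ be the topological entropy of the planar billiard map. Demers and Korepanov [DK, Theorem 2.1] prove the following. If $h>s_0\log4$, then correlations of Hölder observables for the measure of maximal entropy are
$$O\big(m^{-h/(s_0\log2)+2+\varepsilon}\big)$$
for every small $\varepsilon>0$. For the tables of Theorems A and B, Lemma 1(b) gives $s_0(\eta,n)\le2/n$ for every $n$ and a suitable $\eta$. The decay is therefore faster than any power. ∎

## References

[BD] V. Baladi, M. F. Demers, *On the measure of maximal entropy for finite horizon Sinai billiard maps*, J. Amer. Math. Soc. 33 (2020); arXiv:1807.02330.

[BGST] P. Bálint, T. Gilbert, D. Szász, I. P. Tóth, *What mathematical billiards teach us about statistical physics?*, arXiv:2009.06284.

[BT1] P. Bálint, I. P. Tóth, *Exponential decay of correlations in multi-dimensional dispersing billiards*, Ann. Henri Poincaré 9 (2008).

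[BT2] P. Bálint, I. P. Tóth, *An application of Young's tower method: exponential decay of correlations in multidimensional dispersing billiards*, Erwin Schrödinger Institute preprint (2008).

[BT3] P. Bálint, I. P. Tóth, *Example for exponential growth of complexity in a finite horizon multi-dimensional dispersing billiard*, Nonlinearity 25 (2012).

[DK] M. F. Demers, A. Korepanov, *Rates of mixing for the measure of maximal entropy of dispersing billiard maps*, arXiv:2204.04684.

[Ex] *Explicit examples of dispersing billiards on the torus with finite horizon and no corner points*, arXiv:2612.15017.

[FL] D. Finamore, M. Leguil, *A CAT(0)-approach to the marked length spectral rigidity of Sinai billiards*, arXiv:2510.18983.

[GP] J. P. Gaivão, B. Pires, *Multidimensional contracted rotations*, arXiv:2509.17639.

[HSY] B. R. Hunt, T. Sauer, J. A. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

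[HZ] M. Henk, C. Zong, *Segments in ball packings*, Mathematika 47 (2000).

[PS] V. Petkov, L. Stoyanov, *Geometry of Reflecting Rays and Inverse Spectral Problems*, Wiley, 1992.

[SS] N. Simányi, D. Szász, *Hard ball systems are completely hyperbolic*, Ann. of Math. 149 (1999), 35–96.
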